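\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{deff}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}

\begin{document}
\title{\Large\bf An asymptotic Map Color Theorem in all even dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\subsection*{\centering Abstract}
{\em
For every $k\geq 2$ we embed the complete $k$-dimensional complex on $n$ vertices into a connected sum of $g$ copies of $S^k\times S^k$, where $g=\frac{k!}{2(2k+1)!}\,n^{k+1}+O(n^{k+1/2})$. Hence K\"uhnel's generalized Heawood inequality is asymptotically sharp in every even dimension, including its constant. The embeddings are assembled from an infinite family of complexes with abelian symmetry, which are branched covers of the space of metric plane trees with $k+2$ labels.
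}\\
\\
\textbf{MSC 2020:} 57Q35; 57Q15; 05E45; 05C10\\
\textbf{Keywords:} generalized Heawood inequality, Map Color Theorem, neighborly complex, plane tree, branched cover, hypergraph design

\section{Introduction}

A basic task of combinatorial topology is to determine how much topology is needed to accommodate a given combinatorial structure. The model result is the Map Color Theorem of Ringel and Youngs \cite{Ringel}: the complete graph on $n\geq 3$ vertices has genus $\lceil (n-3)(n-4)/12\rceil$. The lower bound, due to Heawood, follows from Euler's formula. The difficulty lies in the constructions, which rely on infinite families of highly symmetric triangulations. Such families of surfaces also motivated Spreer's search for neighborly cyclic $3$-manifolds of infinitely many topological types \cite[Section 5]{Spreer}.

In dimension $2k$ the role of the complete graph is played by the {\em complete $k$-complex} $K_n^k$, the $k$-skeleton of the simplex with $n$ vertices. K\"uhnel \cite{Kuehnel94} conjectured in 1994 that an embedding of $K_n^k$ into a closed $(k-1)$-connected $2k$-manifold $M$ forces the {\em generalized Heawood inequality}
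\begin{equation}\label{eq:heawood}
 \binom{n-k-2}{k+1}\;\leq\;\binom{2k+1}{k}\,\beta_k(M).
\end{equation}
Weaker inequalities were obtained in \cite{GMPPTW,PT,DS}. Adiprasito \cite{Adiprasito} proved (\ref{eq:heawood}) when $K_n^k$ is a subcomplex of a triangulation of $M$, and by a theorem of Adiprasito and Pat\'akov\'a \cite{AP} this covers all piecewise linear (PL) embeddings.

Much less is known about constructions. Equality in (\ref{eq:heawood}) holds for $(k+1)$-neighborly triangulations, such as the $9$-vertex complex projective plane and the $16$-vertex K3 surface, but for each $k\geq 2$ only finitely many of these are known (see the survey \cite{Kuehnel23}). For general $n$ one can spend one summand $S^k\times S^k$ on each $k$-face, which misses (\ref{eq:heawood}) by the factor $2\binom{2k+1}{k}$. We are not aware of an earlier construction which reaches the constant in (\ref{eq:heawood}) as $n\to\infty$, for any $k\geq 2$.

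In this article we give such a construction for all $k\geq 2$. Our main result, Theorem \ref{thm:main}, embeds $K_n^k$ into $(S^k\times S^k)^{\# g}$ with
$$ \binom{2k+1}{k}\cdot 2g\;\leq\;\binom{n-k-2}{k+1}+O(n^{k+1/2}). $$
Thus the asymptotic genus $n^2/12$ of the complete graph continues as $n^3/120$ in dimension $4$, as $n^4/1680$ in dimension $6$, and so on.

As in \cite{Spreer}, the starting point is an infinite family of complexes described by a fixed number of orbits. A cyclic group is too small for this purpose, and in Section \ref{sec:family} we use $\Z_q^{k+1}$ instead. We obtain $2k$-dimensional simplicial complexes with $O(q)$ vertices and of the order of $q^{k+1}$ facets. They are not manifolds, but their singularities have total complexity only $O(q^k)$. In Section \ref{sec:embed} we cover almost all of $K_n^k$ by pieces of such complexes and then remove the singularities, which changes the genus by a term of lower order. Section \ref{sec:further} treats other target manifolds.

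Several ingredients come from elsewhere. The interpretation of the Ringel--Youngs surfaces as branched covers is due to Gross and Alpert \cite{GA}. Our base space is a case of the ribbon graph decomposition of moduli spaces \cite{Strebel,Looijenga}, and our covers are of the type introduced by Hirzebruch \cite{Hirzebruch}. R\"odl and Thomas \cite{RT} used packings to determine the genus of random graphs. The observation that circle factors make large covers homotopically small is used systematically in \cite{ABFG}.

\begin{remark}
The result concerns embeddings, and it is asymptotic. A triangulation of one of our manifolds which contains $K_n^k$ will in general have further vertices. We do not decide whether there are infinitely many $(k+1)$-neighborly combinatorial $2k$-manifolds.
\end{remark}

\section{Preliminaries}\label{sec:prelims}

Throughout, $k\geq 2$ is fixed and all implied constants depend only on $k$. All complexes are finite. We write $f_i(C)$ for the number of $i$-faces of $C$, $C^{(i)}$ for its $i$-skeleton, and $C'$ for its barycentric subdivision. The {\em open star} of a simplex is the union of the relative interiors of all simplices containing it. A {\em simplicial cell complex} is a regular cell complex whose closed cells are simplices, where distinct cells may have the same vertices. Its barycentric subdivision is a simplicial complex. For general position, regular neighborhoods, handles and the $h$-cobordism theorem we refer to \cite{RS}.

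\begin{deff}[Genus]
Let $W_g:=(S^k\times S^k)^{\# g}$. The {\em genus} $\gamma(K)$ of a $k$-dimensional simplicial complex $K$ is the least $g$ such that $K$ has a PL embedding into a PL manifold homeomorphic to $W_g$.
\end{deff}

An {\em almost embedding} of a simplicial complex is a continuous map under which disjoint faces have disjoint images. The next statement combines the existence and the completeness of the obstruction of Pat\'ak and Tancer.

\begin{theorem}[{\cite[Theorems 4 and 6]{PT}}]\label{thm:PT}
Let $k\geq 3$, and let $M$ and $\tilde M$ be closed $(k-1)$-connected PL $2k$-manifolds. Suppose that some homomorphism $H_k(M;\Z)\to H_k(\tilde M;\Z)$ preserves the intersection forms, as is the case for $\tilde M=M$. Then every $k$-complex which almost embeds into $M$ has a PL embedding into $\tilde M$.
\end{theorem}

We also use the existence of hypergraph designs, due to Glock, K\"uhn, Lo and Osthus.

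\begin{theorem}[\cite{GKLO}]\label{thm:design}
Let $F$ be a pure $k$-dimensional simplicial complex. For $0\leq i\leq k$ let $d_i$ be the greatest common divisor, over all sets of $i$ vertices, of the number of $k$-faces of $F$ containing the set. If $t$ is sufficiently large and $d_i$ divides $\binom{t-i}{k+1-i}$ for all $i$, then there are copies of $F$ in $K_t^k$ such that each $k$-face lies in exactly one of them.
\end{theorem}

The divisibility conditions hold whenever $t\equiv k$ modulo $(k+1)!\,d_0\cdots d_k$. The {\em blow-up} $F(q)$ is obtained from $F$ by replacing each vertex by a set of $q$ vertices, and each face by all transversals of the corresponding sets. Finally, we need a measure for the complexity of a complex along a subcomplex.

\begin{deff}[Cost]
Let $D$ be a subcomplex of a simplicial cell complex $X$. For a simplex $\tau$ of $D'$, remove $D$ from the open star of $\tau$ in $X'$, and let $c(\tau)$ be the least number of cells of a CW complex homotopy equivalent to what remains. The {\em cost} of the pair is
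$$\kappa(X,D):=\sum_{\tau\in D'}\big(1+c(\tau)\big).$$
\end{deff}

In particular, $D$ has at most $\kappa(X,D)$ simplices.

\section{An infinite family of complexes with abelian symmetry}\label{sec:family}

\begin{theorem}\label{thm:family}
There is a pure $k$-dimensional simplicial complex $F$ such that, for every sufficiently large prime $q$, there are a $2k$-dimensional simplicial complex $X$ with $O(q)$ vertices and a subcomplex $D$ with the following properties.
\begin{enumerate}
\item[(i)] $X$ contains $F(q)$. The subcomplex $D$ contains $X^{(k-1)}$, but no $k$-face of $F(q)$.
\item[(ii)] $X\setminus D$ is homeomorphic to the interior of a compact smooth $2k$-manifold $H_q$ which is built from handles of index at most $k$ and immerses into $\R^{2k}$. Moreover,
\begin{equation}\label{eq:ratio}
 f_k(F(q))=\binom{2k+1}{k}\,(-1)^k\chi(H_q).
\end{equation}
\item[(iii)] $\kappa(X,D)=O(q^k)$.
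\item[(iv)] If $k=2$, the complement of the vertices of $X$ is a connected spin PL $4$-manifold, and every vertex link is a closed connected $3$-manifold of Heegaard genus $O(q)$.
\end{enumerate}
\end{theorem}

We first construct $X$ and establish two lemmas.

Let $I:=\{1,\ldots,k+2\}$. A {\em labeled plane tree} is a tree with at least one edge, a cyclic order of the edges at each vertex, and a map from $I$ to the vertex set such that every vertex of degree $1$ or $2$ receives at least one label. It has at most $2k+1$ edges. Each edge determines a {\em split}, that is, a partition of $I$ into two non-empty sets. Distinct edges give distinct splits, and the set of splits determines the labeled tree apart from the cyclic orders \cite[Theorem 3.1.4]{SS}.

For such a tree $T$ let $\sigma_T$ be the simplex of non-negative edge lengths with sum $1$. By contracting edges of length $0$ we identify each face of $\sigma_T$ with the simplex of a smaller tree. The result is a $2k$-dimensional simplicial cell complex $Q$ whose vertices are the splits. For three labels the same construction gives two triangles with common boundary. For $k=2$ the $f$-vector of $Q$ is $(7,18,32,30,12)$.

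Let $\PP\cong\C P^k$ be the space of non-constant vectors $z\in\C^I$ modulo affine maps of $\C$, and let $\cB\subset\PP$ be the union of the hyperplanes $z_i=z_j$. Given a point of $Q$, attach a flat half-infinite cylinder of circumference $2$ along the closed walk around the metric tree, and add a point $\infty$ at its end. This yields a Riemann surface of genus $0$. Identify it with $\C\cup\{\infty\}$ so that $\infty$ goes to $\infty$, and let $z_i$ be the position of the label $i$. This defines a map $\phi:Q\to\PP$, and $z_i=z_j$ holds exactly if $i$ and $j$ label the same vertex. The following lemma is a special case of known results (cf.\ \cite{Looijenga}).

\begin{lemma}\label{lem:strebel}
For any number of labels greater than two, $\phi$ is a homeomorphism.
\end{lemma}

\begin{proof}
Consider a finite set of at least two points in $\C$. By Strebel's theorem (\cite[Theorem 23.2]{Strebel}, see also \cite[Section 7]{Looijenga}), up to a positive factor there is exactly one quadratic differential with a double pole at $\infty$, at most simple poles at the given points and no other poles, whose closed trajectories fill a dense punctured disc around $\infty$ avoiding the given points. The complement of this disc is a metric plane tree as above. Hence $\phi$ is bijective. Since $Q$ is compact, it remains to check continuity.

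Let $\ell_\nu\to\ell$ in $\sigma_T$, with surfaces $S_\nu$, $S$ and uniformizations $u_\nu$, $u$. Reparametrize the boundary circle of the cylinder by diffeomorphisms which tend to the identity in $C^1$. Choose them so that, on both sides of each edge of positive limit length, they are isometries matching the midpoints, outside shrinking neighborhoods of the ends. Extended as products over the cylinder, they give $(1+o(1))$-quasiconformal embeddings $h_\nu$ into $S_\nu$ of domains which exhaust the complement of the vertices in $S$. Normalize $u_\nu$ so that $u_\nu h_\nu$ agrees with $u$ at $\infty$ and at two further points. These maps form a normal family. Every limit is a conformal embedding, extends over the vertices, and thus equals $u$. Finally, $h_\nu$ maps a small circle around a vertex of $S$ to a curve which separates the corresponding vertices of $S_\nu$ from $\infty$. So the positions of the labels converge.
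\end{proof}

From now on we identify $Q$ with $\PP$. Then $\cB$ is a subcomplex. Let $\Lambda$ be the abelian group with generators $\mu_{ij}$, $i<j$, and the single relation $\sum\mu_{ij}=0$. For $m\geq 1$ consider the projective variety
$$ X_m:=\big\{\,[w_{ij}]_{i<j}\ \big|\ \text{there is } z\in\C^I \text{ with } w_{ij}^m=z_i-z_j \text{ for all } i<j\,\big\}. $$
The group $\Lambda/m\Lambda$ acts on $X_m$, where $\mu_{ij}$ multiplies $w_{ij}$ by $\exp(2\pi\sqrt{-1}/m)$, and the quotient is $\PP$. The stabilizer of a point over $z$ is generated by the $\mu_{ij}$ with $z_i=z_j$. Over each open simplex of $Q$ the projection is a trivial covering. As the fibers are finite and simplices are convex, each sheet extends continuously over the closed simplex. Hence $X_m$ inherits the structure of a simplicial cell complex.

Next we pass to a quotient with few vertices. For an antisymmetric integer matrix $(c_{ij})$ and $S\subseteq I$ put
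$$\zeta_S:=\sum_{i<j,\ i,j\in S}c_{ij}(e_i-e_j)\in\Z^I .$$
We fix $(c_{ij})$ such that
\begin{equation}\label{eq:generic}
 \zeta_I=0,\qquad \zeta_S\neq 0\quad\text{whenever } 2\leq|S|\leq k+1 .
\end{equation}
This is possible since each equation $\zeta_S=0$ defines a proper subspace of the rational solutions of $\zeta_I=0$. Indeed, it fails for the solution supported on a triangle, $c_{ij}=c_{jl}=c_{li}=1$, with $i,j\in S$ and $l\notin S$. Let $q$ be an odd prime exceeding the absolute values of all coordinates of all $\zeta_S$. In particular, $c_{ij}\not\equiv 0$ modulo $q$ for $i\neq j$. Put
$$ A:=\Big\{x\in\Z_q^I\ \Big|\ \sum x_i=0\Big\}\cong\Z_q^{k+1},\qquad G:=\Lambda/2\Lambda\times A .$$
Then $\mu_{ij}\mapsto(\mu_{ij},\,c_{ij}(e_i-e_j))$ defines a surjection $\Lambda/2q\Lambda\to G$. We define $X$ as the quotient of $X_{2q}$ by its kernel, and $D\subset X$ as the preimage of $\cB$. Thus $X/G=Q$ and $X/A=X_2$.

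\begin{lemma}\label{lem:simplicial}
$X_2$ and $X$ are simplicial complexes.
\end{lemma}

\begin{proof}
We have to show that simplices are determined by their vertices. With three labels, $X_2$ is the $\Z_2^2$-cover of a doubled triangle which is branched at all three vertices, that is, the boundary of the octahedron.

In general, let two simplices of $X_2$ have the same vertices. They lie over trees with the same splits, which can differ only in their cyclic orders. If they do differ, some three edges at one vertex are ordered differently. Contracting all other edges, we find two triangles of $X_2$ with the same vertices which lie over two mirror images of a tripod. Pick labels $i<j<l$, one at each leaf. Forgetting the other labels does not change the Riemann surfaces. Hence $w\mapsto[w_{ij}:w_{il}:w_{jl}]$ is defined on both closed triangles and maps them to two distinct triangles of the octahedron with the same vertices. This is impossible.

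So both simplices lie over the same tree $T$, and they differ by an element of $\Lambda/2\Lambda$ which fixes all their vertices. Represent it by a function from the pairs $i<j$ to $\Z_2$. For each split of $T$, this function is constant on the pairs separated by that split. Any two splits separate a common pair. So the function is constant on all pairs of labels at different vertices of $T$, which means that it stabilizes the simplex. This proves the claim for $X_2$.

Consequently, two simplices of $X$ with the same vertices lie over one tree $T$ and differ by some $x\in A$ fixing these vertices. The stabilizer in $A$ of a simplex consists of the vectors whose sum over the labels at each vertex of its tree vanishes. So the sum of $x$ vanishes on both sides of every split of $T$, and therefore at every vertex of $T$. Hence the two simplices coincide.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:family}]
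(i) Call a labeled plane tree {\em spanning} if each vertex has exactly one label. Let $F\subset X_2$ consist of the $k$-simplices over spanning trees and their faces. Each vertex of $X_2$ has $q$ preimages in $X$, so $X$ has $O(q)$ vertices. Each $k$-simplex of $F$ has $q^{k+1}$ preimages, and by Lemma \ref{lem:simplicial} these are exactly the transversals of the fibers over its vertices. So the preimage of $F$ is $F(q)$, and none of its $k$-faces lies in $D$. A tree with at most $k$ edges has two labels at one vertex, hence $X^{(k-1)}\subseteq D$.

\medskip
(ii) Normalizing $z_1=0$ and $z_2=1$ identifies $U:=\PP\setminus\cB$ with the complement of a hyperplane arrangement in $\C^k$. This is a smooth affine variety, and thus the interior of a compact manifold with handles of index at most $k$ \cite{AF}. The same is true for its $|G|$-sheeted unbranched cover $X\setminus D$, and the projection is an immersion into $\C^k$. Forgetting the points $z_{k+2},\ldots,z_3$ one at a time exhibits $U$ as an iterated bundle whose fibers are planes with $k+1,\ldots,2$ punctures. Therefore
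$$\chi(H_q)=(-1)^k\,k!\,|G|.$$
On the other hand, there are $k!/\prod(\delta_i-1)!$ trees on $I$ with given degrees $\delta_i\geq 1$, $\sum\delta_i=2k+2$. Each of them has $\prod(\delta_i-1)!$ systems of cyclic orders, and there are $\binom{2k+1}{k}$ degree sequences. Hence $f_k(F(q))=\binom{2k+1}{k}\,k!\,|G|$, which is (\ref{eq:ratio}).

\medskip
(iii) Let $\tau$ be one of the boundedly many simplices of $\cB'$, let $z$ be its barycenter and $O$ its open star in $Q'$. The stabilizers over $z$ have order at least $q$, so $\tau$ has at most $|G|/q=O(q^k)$ preimages. The preimage of $O$ is the disjoint union of their open stars. So it suffices to show that the preimage of $O\setminus\cB$ is homotopy equivalent to a complex with $O(q^k)$ cells.

The point $z$ has two neighborhood bases: the copies of $O$ shrunk towards $z$, and the small round balls $B$ in an affine chart. Within each basis, all inclusions are homotopy equivalences after $\cB$ is removed. Interleaving the two bases shows that $B\setminus\cB\hookrightarrow O\setminus\cB$ is a homotopy equivalence. The complement of a non-empty central arrangement is the product of $\C^*$ with an affine slice. Hence $B\setminus\cB\simeq S^1\times C$, where $C$ is a finite complex independent of $q$ and the circle is given by scalar multiplication centered at $z$.

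The monodromy $\zeta\in G$ of this circle is the image of the sum of all $\mu_{ij}$ with $z_i=z_j$. Its component in $A$ is $\sum_S\zeta_S$, where $S$ runs through the classes of coinciding labels. These vectors have disjoint supports, and by (\ref{eq:generic}) at least one of them is non-zero modulo $q$. Thus $\zeta$ has order at least $q$. The induced cover of $S^1\times C$ is therefore a circle bundle over a cover of $C$ with at most $|G|/q$ sheets. Up to homotopy, two cells for each cell of this base suffice.

\medskip
(iv) Let $k=2$. All multiple points of the six lines of $\cB$ are vertices of $Q$. Away from its vertices, $X$ is therefore a complex surface, ramified with index $2q$ along $D$. This surface is connected since the $\mu_{ij}$ generate $G$. The edge links of $X$ are homology $2$-spheres and homology manifolds, hence $2$-spheres. So the vertex links are closed $3$-manifolds, and the complement of the vertices is a PL manifold.

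Let $\Omega=y_0\,dy_1\wedge dy_2+y_1\,dy_2\wedge dy_0+y_2\,dy_0\wedge dy_1$ in homogeneous coordinates on $\PP$. Then $\Omega/\prod w_{ij}$ is a nowhere vanishing holomorphic $2$-form on $X_2$ minus its vertices. Its pull-back to $X$ vanishes to the even order $q-1$ along $D$. Hence the first Chern class is divisible by $2$, and the manifold is spin.

Let $v$ be a vertex of $X$ with link $L$. Comparing neighborhood bases as in (iii), we see that $L$ is homotopy equivalent to a manifold $\Sigma$ which covers $S^3$, branched along two or three Hopf circles. The deck group is the stabilizer of $v$. It has order $O(q^2)$ and is generated by the meridians, so $\Sigma$ is connected. The Hopf fibration lifts to a Seifert fibration of $\Sigma$. Since $\zeta$ has order at least $q$, its base is a cover of $S^2$ with $O(q)$ sheets and at most three branch values, and all exceptional fibers lie over the two or three Hopf circles. So the genus of the base and the number of exceptional fibers are $O(q)$, and thus $\Sigma$ has Heegaard genus $O(q)$. As its base is orientable, $\Sigma$ is prime. By geometrization, a closed orientable $3$-manifold with the fundamental group of $\Sigma$ is homeomorphic to $\Sigma$ or is a lens space \cite[Section 2.1]{AFW}. This gives the bound for $L$.
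\end{proof}

\section{Embeddings of complete complexes}\label{sec:embed}

\begin{theorem}[Main theorem]\label{thm:main}
For every fixed $k\geq 2$,
$$\gamma(K_n^k)\;\leq\;\frac{\binom{n}{k+1}}{2\binom{2k+1}{k}}+O(n^{k+1/2}).$$
For $k\geq 3$ the bound is realized by PL embeddings into $W_g$ with its standard PL structure.
\end{theorem}

The proof rests on two lemmas. The first one removes singularities of small cost. We work with two copies of a manifold $H$, because they fit together into the boundary of $H\times[0,1]$.

\begin{lemma}\label{lem:desing}
Let $k\geq 3$. Let $\cX$ be a $(k-1)$-connected simplicial cell complex of dimension at most $2k$, let $\cD$ be a subcomplex, and put $\kappa:=\kappa(\cX,\cD)$. Suppose that $\cX\setminus\cD$ is homeomorphic to two disjoint copies of the interior of a compact smooth $2k$-manifold $H$, possibly disconnected, which is built from handles of index at most $k$ and immerses into $\R^{2k}$. Then every $k$-dimensional subcomplex $K$ of $\cX$ which is simplicial has a PL embedding into $W_g$ for some $g\leq|\chi(H)|+O(\kappa)$.
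\end{lemma}

\begin{proof}
We proceed in four steps:
\begin{enumerate}
\item replace $\cD$ by $O(\kappa)$ cells of dimension at most $k$, keeping an almost embedding of $K$,
\item thicken the result inside $S^{2k+1}$ and push $K$ to the boundary,
\item make the thickening $(k-1)$-connected,
\item identify its boundary.
\end{enumerate}

{\bf 1.} Let $Y\subset\cX''$ be the order complex of the set of simplices of $\cX'$ which are not in $\cD'$. For $\tau\in\cX'$ let $Y_\tau\subseteq Y$ be the order complex of those among them which contain $\tau$. Then $Y$ is a deformation retract of $\cX\setminus\cD$, and $Y_\tau$ is a deformation retract of the open star of $\tau$ with $\cD$ removed.

We construct $(k-1)$-connected complexes $Z_\tau\supseteq Y_\tau$ in order of decreasing dimension of $\tau$. If $\tau\notin\cD'$, then $Y_\tau$ is a cone and we put $Z_\tau:=Y_\tau$. If $\tau\in\cD'$, we obtain $Z_\tau$ by attaching a number $a(\tau)$ of new cells to $Y_\tau\cup\bigcup_{\rho\supsetneq\tau}Z_\rho$. This union consists of $Y_\tau$ and the cells introduced for the simplices $\rho\supsetneq\tau$ of $\cD'$. So it is homotopy equivalent to a CW complex with at most $c(\tau)+\sum_\rho a(\rho)$ cells. Coning off the $(k-1)$-skeleton of that complex shows that $(k-1)$-connectivity can be achieved with
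$$ a(\tau)\leq 1+c(\tau)+\sum_{\rho\in\cD',\ \rho\supsetneq\tau}a(\rho)$$
cells of dimension at most $k$. We attach each cell as a simplicial mapping cone, so that all spaces remain simplicial complexes. Each $\rho$ has fewer than $2^{2k+1}$ non-empty faces. Summing over one dimension at a time therefore gives $\sum a(\tau)=O(\kappa)$.

Let $Z:=\bigcup Z_\tau$. By construction, $Z_\tau\cap Z_\rho$ equals $Z_{\tau\cup\rho}$ if $\tau\cup\rho$ is a simplex of $\cX'$, and is empty otherwise. So the complexes $Z_v$, for the vertices $v$ of $\cX'$, form a cover of $Z$ with nerve $\cX'$ whose non-empty intersections are $(k-1)$-connected. By the nerve theorem \cite{Bjoerner}, $Z$ is $(k-1)$-connected.

Since each $Z_\tau^{(k)}$ is $(k-1)$-connected, induction over skeleta gives a map $s:K\to Z^{(k)}$ which sends each simplex $\tau_0\subset\cdots\subset\tau_i$ of $K''$ into $Z_{\tau_0}$. If $\tau,\rho\in K'$ lie in disjoint faces of $K$, then no simplex of $\cX'$ contains both, and $Z_\tau\cap Z_\rho=\emptyset$. Hence $s$ is an almost embedding.

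\medskip
{\bf 2.} The manifold $V:=H\times[0,1]$ immerses into $\R^{2k+1}$ and is a regular neighborhood of a complex of dimension at most $k$. Once this spine is in general position, the immersion is injective on it, and hence on a small regular neighborhood of it. So we may regard $V$ as a PL submanifold of $S^{2k+1}$. We will use the following consequence of general position.
\begin{itemize}
\item[$(*)$] If a compact submanifold $N\subset S^{2k+1}$ of codimension $0$ is built from handles of index at most $k$, then the closure of its complement is $(k-1)$-connected and the pair $(N,\partial N)$ is $k$-connected.
\end{itemize}
Let $E$ be the closure of the complement of $V$. Identify $\cX\setminus\cD$ with the interior of $H\times\{0,1\}$, so that $Y\subset\partial V$. Approximate the inclusion $Y^{(k)}\to\partial V$ by a non-degenerate PL map $j$ homotopic to it. By $(*)$ and general position, $j$ extends to a PL map $Z^{(k)}\to E$ which maps $Z\setminus Y$ injectively into the interior of $E$. If the approximation is close enough, $j\circ s$ is still an almost embedding. The polyhedron $P:=V\cup j(Z^{(k)})$ is homotopy equivalent to $V\cup_Y Z$.

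Triangulate $S^{2k+1}$ so that $V$ and $P$ are full subcomplexes, with mesh small compared to the distances between the images of disjoint faces of $K$. Let $N$ be a derived neighborhood of $P$. Since $P\setminus V$ has dimension at most $k$, the manifold $N$ is built from handles of index at most $k$. Push $j\circ s$ slightly into the interior of $E$ along a collar, and then off $j(Z^{(k)})$ by general position, staying inside $N$. The natural retraction $N\setminus P\to\partial N$ moves each point within one simplex. Composing with it, we obtain an almost embedding $f:K\to\partial N$, which we may take to be PL.

\medskip
{\bf 3.} The inclusion $Y\to H\times\{0,1\}$ is a homotopy equivalence, and $Z$ is $(k-1)$-connected. Therefore
$$H_i(N)\cong H_i(V,Y)\cong H_{i-1}(H)\qquad\text{for } 1\leq i\leq k-1,$$
and by van Kampen's theorem $\pi_1(N)$ is generated by one element for each component of $H$. For these $i$ the group $\tilde H_{i-1}(Y)$ is a quotient of $H_i(Z,Y)$, which has $O(\kappa)$ generators. Hence $\pi_1(N)$ and all $H_i(N)$ with $i\leq k-1$ have $O(\kappa)$ generators.

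We now kill $\pi_1(N),\ldots,\pi_{k-1}(N)$ in turn. By $(*)$ and general position, an element of $\pi_i(N)$, $i\leq k-1$, is represented by an embedded sphere in $\partial N$ which misses $f(K)$, and this sphere bounds a properly embedded disc in the closure of the complement of $N$. A regular neighborhood of the disc is a handle of index $i+1\leq k$, which we add to $N$. Each such handle adds at most one generator to $H_{i+1}(N)$ and leaves the higher homology unchanged. By the Hurewicz theorem, $O(\kappa)$ handles suffice in total. The resulting manifold, again called $N$, is $(k-1)$-connected and has a spine of dimension at most $k$. So it is homotopy equivalent to a wedge of $g$ spheres of dimension $k$, where
$$g=|\chi(N)-1|\leq|\chi(H)|+O(\kappa).$$

{\bf 4.} Represent a basis of $H_k(N)$ by disjoint embedded spheres in the interior of $N$, and join them by arcs in the pattern of a tree. Spheres of codimension at least $3$ are PL unknotted in $S^{2k+1}$. So a regular neighborhood $N_1$ of this union is a boundary connected sum of $g$ copies of $S^k\times D^{k+1}$. The region between $\partial N_1$ and $\partial N$ is simply connected by general position, and so are its two boundary components. Its homology relative to $\partial N_1$ vanishes by excision. By the $h$-cobordism theorem, $\partial N$ is PL homeomorphic to $\partial N_1=W_g$. Hence $K$ almost embeds into $W_g$, and Theorem \ref{thm:PT} completes the proof.
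\end{proof}

\begin{lemma}\label{lem:packing}
Let $F$ and $q$ be as in Theorem \ref{thm:family}. Suppose that $K:=K_n^k$ contains a positive even number $r$ of copies of $F(q)$, no two of which share a $k$-face, and let $u$ be the number of $k$-faces in none of them. Then
$$\gamma(K)\leq\frac r2\,|\chi(H_q)|+O(e),\qquad\text{where } e:=rq^k+u+n^k .$$
For $k\geq 3$ the standard PL structure of $W_g$ can be used.
\end{lemma}

\begin{proof}[Proof for $k\geq 3$]
Glue a copy of $X$ to $K$ along each copy of $F(q)$, and add a cone over the $(k-1)$-skeleton of the result. This gives a $(k-1)$-connected simplicial cell complex $\cX\supset K$. Let $\cD$ be the union of the copies of $D$, the $u$ remaining faces and the cone. It has $O(e)$ simplices. By Theorem \ref{thm:family}(i), $\cX\setminus\cD$ is the disjoint union of $r$ copies of $X\setminus D$. For $\tau\in\cD'$, the open star of $\tau$ with $\cD$ removed is the disjoint union of the corresponding sets in those copies of $X$ which contain $\tau$. Hence $\kappa(\cX,\cD)\leq r\kappa(X,D)+O(e)=O(e)$. Now apply Lemma \ref{lem:desing}, where $H$ consists of $r/2$ copies of $H_q$.
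\end{proof}

\begin{proof}[Proof for $k=2$]
Theorem \ref{thm:PT} is not available here, so we construct the embedding directly. By a {\em piece} we mean one of $r$ copies of the pair $(X,F(q))$, or one of $u$ copies of the boundary of the $5$-simplex with a distinguished triangle. Then $K$ is obtained from the distinguished $2$-complexes of the pieces by identifying edges and vertices.

\medskip
{\bf 1.} {\em Truncation.} Delete a small open conical neighborhood of each vertex from each piece, and let $R$ be the disjoint union of the resulting compact $4$-manifolds. The truncation $X^\circ$ of $X$ is a spin manifold with $\chi(X^\circ)=\chi(H_q)+O(q^2)$, since $D$ has $O(q^2)$ simplices. By Theorem \ref{thm:family}(iv), the Heegaard genera of its boundary components add up to $O(q^2)$. It is built from a collar of its boundary by one $i$-handle for each $i$-simplex of $X$, $i\geq 1$. As $X$ has $O(q^2)$ edges, the fundamental groups of $X^\circ$ and of its double have $O(q^2)$ generators.

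Let $M$ be the disjoint union of $r/2$ doubles of $X^\circ$ and $u$ copies of $S^4$. Each double contains two disjoint copies of $X^\circ$, so $R\subset M$. We record the following properties, all of which will be preserved.
\begin{itemize}
\item[$(**)$] $M$ is a closed spin PL manifold of signature $0$ with $\chi(M)=r\chi(H_q)+O(e)$, and the fundamental groups of its components have $O(e)$ generators altogether.
\end{itemize}

{\bf 2.} {\em Identifying edges.} Each truncated edge has a neighborhood $[0,1]\times B$ in $R$, where $B$ is a $3$-ball. This neighborhood meets $\partial R$ in $\{0,1\}\times B$, and it meets the distinguished $2$-complex in $[0,1]\times C$, where $C$ is the cone over finitely many points of $\partial B$.

Consider two truncated edges which represent the same edge of $K$, with neighborhoods $[0,1]\times B_1$ and $[0,1]\times B_2$ parametrized in the same direction. Choose small balls $b_i$ in the interior of $B_i$ which miss $C_i$, and prolong $[0,1]\times b_i$ through an outer collar of $R$ to a $4$-ball $[-1,2]\times b_i$. Delete the interiors of these two $4$-balls and glue their boundaries by the restriction of $\mathrm{id}\times\psi$, where $\psi:b_1\to b_2$ is chosen so that $M$ remains oriented. Now $R$ contains $[0,1]\times(B_1\# B_2)$. Join the apexes of $C_1$ and $C_2$ by an arc in $B_1\# B_2$ which otherwise misses them. Inside a regular neighborhood of this arc, replace $C_1\cup C_2$ by a single cone with the same end points. Taking the product with $[0,1]$ merges the two truncated edges into one, which again has a neighborhood of the above form.

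This operation is a connected sum or a handle addition on $M$, and it performs two such operations on $\partial R$. After $O(e)$ repetitions, $R$ contains a properly embedded copy of the truncation of $K$. Property $(**)$ still holds, and the Heegaard genera of the components of $\partial R$ add up to $O(e)$.

\medskip
{\bf 3.} {\em Restoring vertices.} The link of a vertex $v$ of $K$ is a connected graph $\Gamma_v$, and so it lies in one component $L_v$ of $\partial R$. Step 2 only joined boundary components belonging to the same vertex of $K$, so the $L_v$ are distinct. Let $h$ be the Heegaard genus of $L_v$. By general position, $\Gamma_v$ misses the spine of one side of a minimal Heegaard splitting. Hence it lies in a handlebody $J\subset L_v$ of genus $h$.

The part $J\times[0,1]$ of an outer collar of $R$ is a boundary connected sum of $h$ copies of $S^1\times D^3$. Perform surgery on the $h$ core circles, with framings that keep $M$ spin. For any choice of framings, this turns $J\times[0,1]$ into a boundary connected sum of $h$ copies of $D^2\times S^2$, that is, into a $4$-ball with $2$-handles. After an ambient isotopy, the graph $\Gamma_v$ in its boundary misses the belt circles of these handles, and after a further one it lies in the boundary of the $4$-ball. So $\Gamma_v$ bounds a properly embedded cone in this manifold. Doing this for all $v$ takes $O(e)$ surgeries and completes a PL embedding $K\subset M$.

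\medskip
{\bf 4.} {\em The topological type.} Every component of $M$ meets $K$, so $M$ is now connected. By $(**)$, it becomes simply connected after $O(e)$ further spin surgeries along circles, which can be chosen disjoint from $K$. Its intersection form is then even and has signature $0$. By Freedman's classification \cite{Freedman}, $M$ is homeomorphic to $W_g$, where $2g+2=\chi(M)=r\chi(H_q)+O(e)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $n$ is large. Choose a prime $q$ with $\sqrt n\leq q\leq 2\sqrt n$. Let $t\leq n/q$ be the largest integer which satisfies the divisibility conditions of Theorem \ref{thm:design} for $F$. Then $n-tq=O(\sqrt n)$. Choose $t$ disjoint classes of $q$ vertices in $K_n^k$. Decompose $K_t^k$ into copies of $F$ and blow up its vertices to these classes. This yields $O(t^{k+1})$ copies of $F(q)$, and each $k$-face with vertices in $k+1$ different classes lies in exactly one of them. Discard one copy if their number is odd, and let $r$ be the number of those that remain.

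An uncovered $k$-face has a vertex outside the classes, has two vertices in one class, or belongs to the discarded copy. Hence
$$u=O\big(\sqrt n\,n^k+tq^2n^{k-1}+q^{k+1}\big)=O(n^{k+1/2}),\qquad rq^k=O(t^{k+1}q^k)=O(n^{k+1/2}).$$
By (\ref{eq:ratio}),
$$\binom{2k+1}{k}\,r\,|\chi(H_q)|=r\,f_k(F(q))\leq\binom{n}{k+1},$$
and the theorem follows from Lemma \ref{lem:packing}.
\end{proof}

\section{Further results}\label{sec:further}

So far we have not used the lower bound (\ref{eq:heawood}) for PL embeddings from \cite{Adiprasito,AP}. Combining it with Theorem \ref{thm:main} determines the genus asymptotically.

\begin{cor}[Asymptotic Map Color Theorem]\label{cor:map}
For every fixed $k\geq 2$,
$$\gamma(K_n^k)=\frac{k!}{2\,(2k+1)!}\,n^{k+1}+O(n^{k+1/2}).$$
\end{cor}

By \cite{AP}, a complex which PL embeds into a PL manifold is a subcomplex of a triangulation of it. So the same formula gives the least $g$ for which some combinatorial manifold homeomorphic to $W_g$ has $n$ vertices any $k+1$ of which span a face.

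For $k\geq 3$ the target need not be $W_g$. We put $\operatorname{sign}(M):=0$ if $k$ is odd.

\begin{cor}\label{cor:other}
For every $k\geq 3$ there is a constant $C_k$ such that $K_n^k$ has a PL embedding into every closed $(k-1)$-connected PL $2k$-manifold $M$ with
$$\binom{2k+1}{k}\big(\beta_k(M)-|\operatorname{sign}(M)|\big)\;\geq\;\binom{n}{k+1}+C_k\,n^{k+1/2}.$$
\end{cor}

\begin{proof}
By the classification of skew-symmetric and of indefinite symmetric unimodular forms, the intersection form of $M$ contains that of $W_g$ whenever $2g\leq\beta_k(M)-|\operatorname{sign}(M)|-2$. Now apply Theorems \ref{thm:main} and \ref{thm:PT}.
\end{proof}

In particular, let $k\geq 3$ be odd and let $M$ be any closed $(k-1)$-connected PL $2k$-manifold with $\beta_k(M)>0$. By Corollary \ref{cor:other} and (\ref{eq:heawood}), the largest complete $k$-complex which PL embeds into $M$ has $h+O(\sqrt h)$ vertices, where
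$$h=\left(\frac{(2k+1)!}{k!}\,\beta_k(M)\right)^{1/(k+1)}.$$

The exponent $k+1/2$ in Theorem \ref{thm:main} arises only in the final packing. A single member of the family of Section \ref{sec:family} has $O(q)$ vertices and cost $O(q^k)$. This suggests the following sharper statement.

\begin{conj}
The error term in Corollary \ref{cor:map} can be replaced by $O(n^k)$.
\end{conj}

\end{document}
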